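\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\wit}{\mathsf{wit}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXPSPACE}{\mathsf{EXPSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\la}{\mathtt{a}}
\newcommand{\lb}{\mathtt{b}}
\newcommand{\Walk}{\textsc{Walk}}
\newcommand{\Up}{\textsc{Up}}
\newcommand{\Pre}{\mathsf{Pre}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Dig}{\mathsf{Dig}}
\newcommand{\Cube}{\mathsf{Cube}}

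\title{Parametric timed automata with two clocks capture PSPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The solution set of a parametric timed automaton (PTA) consists of the
parameter valuations under which a final state can be reached. With one clock
these sets are semilinear, and with three clocks PTA simulate counter machines.
What two clocks can express has been unclear since Alur, Henzinger and Vardi
introduced the model.

We show that two clocks are as expressive as any number of clocks, at
polynomial cost. A set $L\subseteq\N^r$ is in $\PSPACE$ if, and only if, it is
the projection of the solution set of a two-clock PTA with $r+2$ parameters,
where suitable values of the two additional parameters can be computed in
polynomial time. Moreover, there is one fixed PTA with two clocks and two
parameters whose solution set is $\PSPACE$-complete. Both numbers are optimal.
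This strengthens the theorem of Fearnley and Jurdzi\'nski on two-clock timed
automata, whose hard instances have a growing number of states and constants.

The proof has two parts. We first store a quantified Boolean formula in the
continued fraction of a rotation, from which a fixed one-counter automaton can
evaluate it. We then show that a one-counter automaton can verify every
polynomial-time property of its own parameters with the help of witnesses of
polynomial length.
\end{abstract}

\tableofcontents

\section{Introduction}

\noindent{\bf Background.}
Timed automata~\cite{AD94} are finite automata with clocks that are compared
with integer constants. In the \emph{parametric timed automata} (PTA) of Alur,
Henzinger and Vardi~\cite{AHV93} some of these constants are left open. The
object of interest is then the \emph{solution set}, which consists of the
parameter valuations under which a final state is reachable. The reachability
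problem asks whether this set is non-empty, and parameter synthesis asks for a
description of it; see the survey~\cite{Andre19}.

Call a clock \emph{parametric} if it is compared with a parameter. There is a
wide gap between one and three parametric clocks~\cite{AHV93}. With one,
solution sets are definable in Presburger arithmetic. With three, PTA simulate
two-counter machines, even if there is just one parameter~\cite{BBLS15}. For two
clocks, Alur, Henzinger and Vardi observed that divisibility becomes
expressible, and they left the case open. Bundala and Ouaknine~\cite{BO17}
related two parametric clocks to parametric one-counter automata and obtained
decidability of reachability for one parameter. G\"oller and
Hilaire~\cite{GH20} proved that this problem is $\EXPSPACE$-complete, and
proposed their pumping techniques as an approach to several parameters. Behind
this line of work lies the question whether two clocks, which amount to a single
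counter, are essentially weaker than three.

Without parameters, reachability in two-clock timed automata is
$\PSPACE$-complete. This was proved by Fearnley and Jurdzi\'nski~\cite{FJ15},
using a correspondence with bounded one-counter automata due to Haase, Ouaknine
and Worrell~\cite{HOW16}. It does not answer the question above. The hard
automata grow with the formula they encode, and so does their number of distinct
constants, whereas a PTA has a fixed number of states and parameters. One could
well expect this to make a difference. Integer programming becomes tractable in
fixed dimension~\cite{Len83}, and the undirected version of bounded one-counter
reachability is solvable in polynomial time~\cite{AHT06}. To our knowledge, no
two-clock PTA was known to have even an $\NP$-hard solution set.

\medskip
\noindent{\bf Our contribution.}
We determine the expressive power of two clocks up to polynomial projections,
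that is, projections for which a preimage can be computed in polynomial time.
The Capture Theorem (Theorem~\ref{thm capture}) states that the polynomial
projections of solution sets of two-clock PTA are exactly the sets in $\PSPACE$,
and that it always suffices to project away two parameters. In particular, every
PTA can be replaced by one with two clocks and two additional parameters of
polynomial bit length (Corollary~\ref{cor elimination}). On the way we construct
one fixed PTA with two clocks and two parameters whose solution set is
$\PSPACE$-complete (Theorem~\ref{thm fixed}). Thus a reachability question about
an arbitrary timed automaton can be compiled into two integers, to be inserted
into a two-clock automaton that never changes. Our automata have no further
clocks and use equality guards only.

The Capture Theorem also rules out an algorithm for the reachability problem
(Remark~\ref{rem emptiness}), but its content is the quantitative statement,
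which an encoding of Hilbert's tenth problem does not provide. Solutions of a
polynomial equation can be checked in polynomial time, so short Diophantine
witnesses do not lead beyond $\NP$. That they suffice for $\NP$ is a conjecture
of Adleman and Manders~\cite{AM76}, which we do not use.

The first part of the proof concerns hardness. We reduce quantified Boolean
formulas to \emph{zigzags}, which are walks on the integers that change sign at
every step and draw their steps from a table. As in~\cite{FJ15}, the values of
Boolean variables are checked by counting. Unlike there, no control states are
available, and the order of the checks is enforced by the sizes of the steps.
We then store the table in the continued fraction of a rotation. Continued
fractions were used for hardness with a fixed number of integers by Nguyen and
Pak~\cite{NP17}, who read them with alternating quantifiers. We read them with a
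$\pm1$ walk driven by the rotation. The extrema and zeros of similar walks are
studied in~\cite{BR09,BF25}.

The second part shows how an automaton can verify that its parameters hold the
intended table. Here one needs to bound one parameter from above by a polynomial
in another. We do this with the graphs behind the Fine--Wilf theorem for three
periods~\cite{AR91,CMR99}. We borrow from Gambhir's recent work on word
equations~\cite{Gam26} the idea of applying one test to the images of a vector
under several commuting matrices; our matrices come from a compactness argument.
That such a bound and divisibility yield multiplication goes back to
Kosovskii~\cite{Kos74}. The walk from the first part then gives access to
digits, after which classical arithmetization~\cite{AM76,JM84,Mat93} applies.

\medskip
\noindent{\bf Overview of this paper.}
Section~\ref{sec prelim} fixes notation and states the results.
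Section~\ref{sec poca} passes to one-counter automata.
Sections~\ref{sec zigzag} and~\ref{sec rotation} form the first part of the
proof, and Sections~\ref{sec cube} and~\ref{sec digits} form the second. They
are combined in Section~\ref{sec proof}.

\section{Preliminaries}\label{sec prelim}

We write $\N=\{0,1,\ldots\}$, and intervals such as $[a,b]$ and $(a,b)$ consist
of integers. Numbers are always encoded in binary, and $\|\mu\|$ is the total
bit length of a tuple $\mu$. For a word $u$, $|u|$ is its length and $|u|_\la$
is the number of occurrences of the letter $\la$.

A \emph{PTA} is a tuple $\A=(Q,\Omega,P,R,\ell_{init},F)$ with finite sets $Q$
of control states, $\Omega$ of clocks, $P$ of parameters and $R$ of rules, an
initial state $\ell_{init}\in Q$ and final states $F\subseteq Q$. A rule
$(\ell,\omega\bowtie e,Z,\ell')$ consists of two states, a \emph{guard} with
$\omega\in\Omega$, $e\in P\cup\N$ and ${\bowtie}\in\{<,\leq,=,\geq,>\}$, and a
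set $Z\subseteq\Omega$. Fix a valuation of the parameters in $\N$. To apply the
rule in state $\ell$, one increases all clocks by a common delay $t\in\N$ such
that the guard holds, resets the clocks in $Z$ to $0$, and moves to $\ell'$. We
fix an order on $P$ and view valuations as tuples. The \emph{solution set}
$\Sol(\A)\subseteq\N^{|P|}$ consists of the valuations under which a final state
is reachable from $\ell_{init}$ with all clocks initially $0$.

The following facts are known. For the first, note that clock values only need
to be stored up to the largest constant or parameter value plus one.

\begin{theorem}[\cite{AD94,AHV93}]\label{thm known}
The solution set of every PTA is in $\PSPACE$. If the PTA has at most one
parametric clock, then its solution set is semilinear.
\end{theorem}

\begin{definition}\label{def projection}
A set $L\subseteq\N^r$ is a \emph{polynomial projection} of
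$S\subseteq\N^{r+k}$ if there is a polynomial-time computable function
$\wit:\N^r\to\N^k$ such that for all $\mu\in\N^r$ and $\nu\in\N^k$,
\[
(\mu,\nu)\in S\ \Longrightarrow\ \mu\in L
\qquad\text{and}\qquad
\mu\in L\ \Longrightarrow\ (\mu,\wit(\mu))\in S.
\]
\end{definition}

The first implication concerns all $\nu$, however large. So $L$ is the
projection of $S$ in the usual sense. We can now state our results.

\begin{theorem}[Capture Theorem]\label{thm capture}
For every $r\geq1$ and $L\subseteq\N^r$ the following are equivalent.
\begin{enumerate}
\item $L$ is in $\PSPACE$.
\item $L$ is a polynomial projection of the solution set of some PTA.
\item $L$ is a polynomial projection of the solution set of a PTA with two
clocks and $r+2$ parameters, all of whose guards are equalities.
\end{enumerate}
\end{theorem}

\begin{corollary}[Clock elimination]\label{cor elimination}
For every PTA $\A$ there are a PTA $\B$ with two clocks and two additional
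parameters, and a polynomial-time computable function $\wit$, such that for all
valuations $\mu$,
\[
\mu\in\Sol(\A)\iff\exists p,q\in\N:\ (\mu,p,q)\in\Sol(\B)
\iff(\mu,\wit(\mu))\in\Sol(\B).
\]
\end{corollary}

\begin{theorem}\label{thm fixed}
There is a PTA with two clocks and two parameters, all of whose guards are
equalities, whose solution set is $\PSPACE$-complete under polynomial-time
many-one reductions.
\end{theorem}

Equality guards with integer values force all delays to be integers. The
automata that we construct therefore have the same solution sets over continuous
time.

\section{From parametric one-counter automata to timed automata with two clocks}
\label{sec poca}

All our constructions are carried out on one-counter automata. This section
introduces them, states the translation into PTA, and outlines the remaining
proof.

\subsection{Parametric one-counter automata}

A \emph{parametric one-counter automaton} (POCA) $\Cc$ is a finite automaton
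with a finite ordered set $P$ of parameters and a counter $z$ that ranges over
$\Z$ and is initially $0$. Each rule carries an update $+e$ or $-e$ with
$e\in P\cup\{0,1\}$, or one of the tests $z\geq0$ and $z\leq0$. The set
$\Sol(\Cc)\subseteq\N^{|P|}$ consists of the valuations under which a final
state is reachable. This is a fragment of the models in~\cite{BO17,GH20}.

A \emph{linear term} is an integer linear combination of the parameters and $1$.
A POCA can add a fixed linear term to $z$. It can compare $z$ with such a term
by subtracting it, testing the sign, and adding it back. We describe POCA as
programs built from these instructions and nondeterministic loops. When we call
a parameter $s^2$ or $\alpha s^2$, this is a single symbol whose name indicates
its intended value.

\begin{theorem}\label{thm translation}
For every POCA $\Cc$ with $r+k$ parameters, where $r,k\geq0$, one can construct
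a PTA $\A$ with two clocks, $r+2$ parameters and only equality guards such that
the following holds.
\begin{enumerate}
\item If $(\mu,p,q)\in\Sol(\A)$, then $(\mu,\nu)\in\Sol(\Cc)$ for some
$\nu\in\N^k$.
\item From $(\mu,\nu)\in\N^{r+k}$ one can compute in polynomial time $p,q\in\N$
such that $(\mu,\nu)\in\Sol(\Cc)$ if, and only if, $(\mu,p,q)\in\Sol(\A)$.
\end{enumerate}
\end{theorem}

The proof combines G\"odel's $\beta$-function with the usual representation of a
counter as a difference of two clocks~\cite{HOW16,BO17}. It is given in
Appendix~\ref{app translation}.

\subsection{Definable relations}

A relation $L\subseteq\N^r$ is \emph{definable} if it is a polynomial projection
of the solution set of a POCA. A witness function needs to be correct and fast
only on $L$, since it can be stopped after polynomially many steps elsewhere.

\begin{lemma}\label{lem closure}
Solution sets of POCA are definable, and so are equalities, inequalities and
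divisibilities between linear terms. Definable relations are closed under
conjunction, disjunction and polynomial projection, and under permuting,
identifying and adding arguments.
\end{lemma}

\begin{proof}
To compare two terms, load their difference and test its sign. To test whether
$e$ divides $e'$, load $e'$, add or subtract $e$ any number of times, and test
for zero. For a conjunction, run the two automata one after the other on
disjoint witness parameters, returning the counter to zero by unit steps in
between. For a disjunction, choose one of them nondeterministically. In both
cases the witnesses are concatenated. Polynomial projections compose, and the
remaining operations only rename or add parameters.
\end{proof}

\subsection{Overview of the proof of the Capture Theorem}

By Theorem~\ref{thm translation}, our task is to show that every set in
$\PSPACE$ is definable.
\begin{itemize}
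\item The Zigzag Lemma (Lemma~\ref{lem zigzag}) turns a quantified Boolean
formula into a table of steps.
\item The Rotation Lemma (Lemma~\ref{lem rotation}) describes a walk that
generates subset sums. The Table Lemma (Lemma~\ref{lem table}) uses it to let a
fixed POCA choose an entry of any table. This proves Theorem~\ref{thm fixed}.
\item The Cube Lemma (Lemma~\ref{lem cube}) bounds a parameter by the cube of
another, up to a constant factor. It implies that multiplication is definable.
\item The Digit Lemma (Lemma~\ref{lem digit}) combines multiplication with the
Rotation Lemma. It implies that all polynomial-time relations are definable, in
particular the graph of the reduction that computes the table.
\end{itemize}

\section{On zigzags}\label{sec zigzag}

In this section we express the truth of a quantified Boolean formula by the
existence of a walk whose only constraint is that its signs alternate.

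\begin{definition}
Let $D$ and $U$ be finite sets of positive integers. A \emph{$(D,U)$-zigzag} is
a sequence of integers $z_0,z_1,\ldots,z_{2l+1}$ with $l\geq0$ and $z_0=0$ such
that
\begin{itemize}
\item $z_{2j}\geq0\geq z_{2j+1}$ for all $j\in[0,l]$,
\item $z_{2j}-z_{2j+1}\in D$ for all $j\in[0,l]$ (the \emph{down-steps}), and
\item $z_{2j}-z_{2j-1}\in U$ for all $j\in[1,l]$ (the \emph{up-steps}).
\end{itemize}
\end{definition}

By a \emph{QBF} we mean a sentence
$\Phi=Q_1X_1\cdots Q_kX_k\,(C_1\wedge\cdots\wedge C_m)$, where each clause $C_i$
contains at most three variables and each variable occurs in some clause. Truth
of QBF is $\PSPACE$-complete~\cite{SM73}.

\begin{lemma}[Zigzag Lemma]\label{lem zigzag}
From a QBF $\Phi$ one can compute in polynomial time positive integers
$d,\Lambda$ and a finite set $U$ of positive even integers such that $\Phi$ is
true if, and only if, some $(\{d\},U)$-zigzag ends in $-\Lambda$.
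\end{lemma}

\subsection{From formulas to sums of vectors}

Let $R_1,\ldots,R_n\subseteq\Z^n$ be finite sets such that the vectors in $R_i$
vanish in all coordinates below $i$. Put $V_0=\{0\}$ and
\begin{equation}\label{eq V}
V_i=\{v+v'+r\mid v,v'\in V_{i-1},\ r\in R_i,\ (v+v'+r)(i)=0\}.
\end{equation}
The vectors in $V_i$ vanish in the coordinates $1,\ldots,i$. In particular
$V_n\subseteq\{0\}$.

\begin{lemma}\label{lem vectors}
From a QBF $\Phi$ one can compute such sets $R_1,\ldots,R_n$ in polynomial time
so that $\Phi$ is true if, and only if, $V_n\neq\emptyset$. All entries of the
vectors in the sets $R_i$ and $V_i$ have absolute value at most $2^n$.
\end{lemma}

\begin{proof}
Let $n=m+2k$ and let $e_1,\ldots,e_n$ be the unit vectors. The variable $X_j$
owns the coordinates $c_j=m+2(k-j)+1$ and $c_j+1$, so inner variables come
first. For $i\in[m,n]$ put
\[
N_{j,i}=\sum_{h\,:\,X_j\text{ occurs in }C_h}2^{i-h}.
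\]
Then $0<N_{j,i}<2^n$, and $N_{j,i}$ doubles when $i$ increases by one. We define
the sets as follows.
\begin{itemize}
\item For $h\in[1,m]$, the set $R_h$ contains the vector
$\sum_j\tau(X_j)e_{c_j}$ for every assignment $\tau$ of the variables of $C_h$
that satisfies $C_h$. The sum ranges over these variables.
\item $R_{c_j}=\{0,\ e_{c_j+1}-N_{j,c_j}e_{c_j}\}$.
\item $R_{c_j+1}=\{-e_{c_j+1}\}$ if $Q_j=\forall$, and
$R_{c_j+1}=\{0,-2e_{c_j+1}\}$ if $Q_j=\exists$.
\end{itemize}
The coordinates $1,\ldots,m$ are never used. Hence $V_m$ consists of all sums
with $2^{m-h}$ summands from $R_h$ for each $h\in[1,m]$. It follows that
\begin{equation}\label{eq range}
0\leq v(c_j)\leq N_{j,i}\quad\text{and}\quad v(c_j+1)=0
\qquad\text{for all }i\in[m,c_j-1]\text{ and }v\in V_i,
\end{equation}
and that $v(c_j+1)\in\{0,1\}$ for $v\in V_{c_j}$. The bound on the entries is
now clear.

For an assignment $\sigma$ of $X_1,\ldots,X_j$ write
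$[\sigma]_i=\sum_{h\leq j}\sigma(X_h)N_{h,i}e_{c_h}$. Let $\Phi_j$ be $\Phi$
without its first $j$ quantifiers. We prove by downward induction on $j\in[0,k]$
that, for $i=m+2(k-j)$,
\begin{equation}\label{eq truth}
[\sigma]_i\in V_i\iff\sigma\text{ satisfies }\Phi_j.
\end{equation}
For $j=0$ this is the lemma.

Let $j=k$. In a sum that forms an element of $V_m$, exactly $N_{h,m}$ summands
assign a value to $X_h$, and coordinate $c_h$ counts those that assign $1$. So
the sum equals $[\sigma]_m$ if, and only if, all its summands agree with
$\sigma$. Such summands exist if, and only if, $\sigma$ satisfies every clause.

Now assume (\ref{eq truth}) for some $j\geq1$. Then $c_j=i+1$. Let $\sigma$
assign $X_1,\ldots,X_{j-1}$, and let $\sigma b$ be its extension by
$X_j\mapsto b\in\{0,1\}$. By the definition of $R_{i+1}$, the vector
$[\sigma]_{i+1}+be_{i+2}$ lies in $V_{i+1}$ if, and only if,
$v+v'=2[\sigma b]_i$ for some $v,v'\in V_i$. Each coordinate of $[\sigma b]_i$
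above $i$ is an endpoint of the range allowed by (\ref{eq range}), so this
equation forces $v=v'=[\sigma b]_i$. Thus
\[
[\sigma]_{i+1}+be_{i+2}\in V_{i+1}\iff\sigma b\text{ satisfies }\Phi_j.
\]
By the same endpoint argument, $[\sigma]_{i+2}\in V_{i+2}$ holds if, and only
if, $V_{i+1}$ contains $[\sigma]_{i+1}+be_{i+2}$ and $[\sigma]_{i+1}+b'e_{i+2}$
for some $b,b'\in\{0,1\}$ with $-(b+b')e_{i+2}\in R_{i+2}$. The last condition
says $b\neq b'$ if $Q_j=\forall$, and $b=b'$ if $Q_j=\exists$. This is
(\ref{eq truth}) for $j-1$.
\end{proof}

\subsection{Proof of the Zigzag Lemma}

Take the sets from Lemma~\ref{lem vectors} and put
\[
\Lambda=2^{n+10},\qquad W_i=\Lambda^{2(n-i)+1}\quad(i\in[0,n]),\qquad
\langle v\rangle=\sum_{h=1}^n v(h)\,\Lambda W_h\quad(v\in\Z^n).
\]
Thus $W_{i-1}=\Lambda^2W_i$ and $W_n=\Lambda$. If $v$ vanishes in the
coordinates $1,\ldots,i$ and its entries have absolute value at most
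$3\cdot2^n$, then
\begin{equation}\label{eq small}
|\langle v\rangle|\leq3\cdot2^n\cdot2W_i/\Lambda\leq0.01\,W_i.
\end{equation}
Define
\[
D_i=\{W_i+\langle v\rangle\mid v\in V_i\},\qquad
U_i=\{2W_{i-1}-W_i-\langle r\rangle\mid r\in R_i\},\qquad
U_{>i}=\bigcup_{h>i}U_h.
\]
All these numbers are even. By (\ref{eq small}),
\[
D_i\subseteq[0.99\,W_i,\,1.01\,W_i],\qquad
U_i\subseteq[1.98\,W_{i-1},\,2.02\,W_{i-1}],\qquad
U_{>i}\subseteq[1,3W_i].
\]

Let $\delta,\delta'\in D_{i-1}$ and $u\in U_i$ come from the vectors $v,v'$ and
$r$. Then $\delta+\delta'-u=W_i+\langle v+v'+r\rangle$. If coordinate $i$ of
$v+v'+r$ is zero, this number lies in $D_i$, and by (\ref{eq V}) all elements of
$D_i$ arise in this way. Otherwise its absolute value is at least
$\Lambda W_i-1.01\,W_i>6W_i$, by (\ref{eq small}). Therefore
\begin{equation}\label{eq filter}
D_i=\{\delta+\delta'-u\mid\delta,\delta'\in D_{i-1},\ u\in U_i\}\cap[0,6W_i].
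\end{equation}

\medskip
\noindent{\em Claim.} Let $i\in[1,n]$. Some $(D_{i-1},U_{>i-1})$-zigzag ends in
$-\Lambda$ if, and only if, some $(D_i,U_{>i})$-zigzag does.

\begin{proof}[Proof of the Claim]
Consider a $(D_i,U_{>i})$-zigzag and one of its down-steps, from $z$ to $z'$.
Write $z-z'=\delta+\delta'-u$ as in (\ref{eq filter}), and replace the step by
$z,\ z-\delta,\ z'+\delta',\ z'$. Since $|z|,|z'|\leq1.01\,W_i$ and
$\delta,\delta'\geq0.99\,W_{i-1}$, the signs alternate. Doing this for all
down-steps gives a $(D_{i-1},U_{>i-1})$-zigzag with the same end.

Conversely, take a $(D_{i-1},U_{>i-1})$-zigzag that ends in $-\Lambda$. Cut it
into pieces by deleting the up-steps from $U_{>i}$. Both ends of a deleted step
have absolute value at most $3W_i$, and so do $0$ and $-\Lambda$. Hence each
piece leads from some $z\in[0,3W_i]$ to some $z'\in[-3W_i,0]$, and
$z-z'\in[0,6W_i]$. The piece consists of $l$ up-steps from $U_i$ and $l+1$
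down-steps, for some $l\geq0$. If $l=0$, then $z-z'\geq0.99\,W_{i-1}>6W_i$. If
$l\geq2$, then
\[
z-z'\leq\bigl(1.01(l+1)-1.98\,l\bigr)W_{i-1}<0.
\]
So $l=1$, and $z-z'\in D_i$ by (\ref{eq filter}). Replacing every piece by one
down-step gives a $(D_i,U_{>i})$-zigzag.
\end{proof}

Let $d=W_0$ and $U=U_{>0}$, which can be computed in polynomial time. We have
$D_0=\{d\}$. By the Claim, some $(\{d\},U)$-zigzag ends in $-\Lambda$ if, and
only if, some $(D_n,\emptyset)$-zigzag does. The latter means that
$\Lambda\in D_n$, that is, $V_n\neq\emptyset$. This proves
Lemma~\ref{lem zigzag}.\qed

\section{On rotations and tables}\label{sec rotation}

A fixed POCA can follow a zigzag if it can choose an element of $U$. In this
section we show how to make that choice with a fixed number of parameters.

\subsection{The Rotation Lemma}

Let $\alpha,\beta$ be positive integers. The \emph{$(\alpha,\beta)$-rotation}
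starts at position $-1$. At a negative position it emits the letter $\la$ and
adds $\alpha$. At a positive position it emits $\lb$ and subtracts $\beta$. At
position $0$ it stops. For a word $u$ over $\{\la,\lb\}$ put
\[
\Psi(u)=(|u|_\la,|u|_\lb)\qquad\text{and}\qquad
\pi(u)=-1+\alpha|u|_\la-\beta|u|_\lb,
\]
so that $\pi(u)$ is the position after emitting $u$. The \emph{height} of a word
is defined by
\[
h(\varepsilon)=0,\qquad h(\la)=1,\qquad h(\lb)=-1,\qquad
h(uv)=h(u)+(-1)^{|u|_\lb}h(v).
\]
It is the location of a walker who starts at $0$ facing upwards, takes one step
per letter, and turns around before each step with letter $\lb$.

Given $K\geq1$ and positive integers $k_0,\ldots,k_{K-1}$, define for
$t\in[0,K-1]$
\begin{align*}
&A_0=\la,\quad B_0=\lb, &&A_{t+1}=A_tB_tB_t, &&B_{t+1}=B_tA_{t+1}^{k_t},\\
&\alpha_K=1,\quad\beta_K=2, &&\beta_t=\beta_{t+1}+k_t\alpha_{t+1},
&&\alpha_t=\alpha_{t+1}+2\beta_t.
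\end{align*}

\begin{lemma}[Rotation Lemma]\label{lem rotation}
Let $(\alpha,\beta)=(\alpha_0,\beta_0)$.
\begin{enumerate}
\item The $(\alpha,\beta)$-rotation emits $A_K$ and stops. Moreover
$|A_K|<\alpha+\beta$.
\item The vectors $\Psi(u)$ of the prefixes $u$ of $A_K$ with $h(u)=1$ are
exactly the vectors
\[
(1,0)+2\sum_{t\in I}\Psi(B_t),\qquad I\subseteq[0,K-1].
\]
\item The only prefix $u$ of $A_K$ with $\pi(u)=k_{K-1}+2$ is $A_{K-1}B_{K-1}$.
Its height is $-(k_0+\cdots+k_{K-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Point 1.} We show the following by induction on $t$. From a position in
$(-\beta_t,0)$ the rotation next emits $A_t$, moving by $\alpha_t$. From a
position in $(0,\alpha_t)$ it next emits $B_t$, moving by $-\beta_t$. For $t=0$
this is the definition.

Let $j\in(-\beta_t,0)$. Both $j+\alpha_t$ and $j+\alpha_t-\beta_t$ lie in
$(0,\alpha_t)$. So from $j$ the rotation emits $A_tB_tB_t=A_{t+1}$ and moves by
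$\alpha_t-2\beta_t=\alpha_{t+1}$. This covers in particular all
$j\in(-\beta_{t+1},0)$. Now let $j\in(0,\alpha_{t+1})$. The rotation first emits
$B_t$. The positions $j-\beta_t+i\alpha_{t+1}$ with $i\in[0,k_t-1]$ lie in
$(-\beta_t,0)$, so it continues with $A_{t+1}^{k_t}$. In total it emits
$B_{t+1}$ and moves by $-\beta_{t+1}$.

Since $-1\in(-\beta_K,0)$ and $\alpha_K=1$, the rotation emits $A_K$ and arrives
at $0$. It is deterministic and stops, so no position repeats. All positions lie
in $(-\beta,\alpha)$, which gives the bound on $|A_K|$.

{\em Point 2.} Put $H_t=1+k_0+\cdots+k_{t-1}$. By induction, $|A_t|_\lb$ is
even, $|B_t|_\lb$ is odd, $h(A_t)=1$ and $h(B_t)=-H_t$. We show by induction
that the non-empty prefixes of $A_t$ have heights in $[2-H_t,1]$, and those of
$B_t$ have heights in $[-H_t,-1]$. This holds for $t=0$. For a non-empty prefix
$u$ of $B_t$ we have
\begin{equation}\label{eq hA}
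h(A_tu)=1+h(u)\in[1-H_t,0],\qquad h(A_tB_tu)=1-H_t-h(u)\in[2-H_t,1].
\end{equation}
So the non-empty prefixes of $A_{t+1}$ have heights in
$[1-H_t,1]\subseteq[2-H_{t+1},1]$. For such a prefix $u$ and $i\in[0,k_t-1]$ we
obtain
\begin{equation}\label{eq hB}
h(B_tA_{t+1}^iu)=-H_t-i-h(u)\in[-H_t-i-1,-1]\subseteq[-H_{t+1},-1],
\end{equation}
which completes the induction.

Let $Z_t=\{\Psi(v)\mid A_t=uv,\ h(u)=1\}$ and
$Z_t'=\{\Psi(v)\mid B_t=uv,\ h(u)=-H_t\}$. Then $Z_0=Z_0'=\{0\}$. The height in
(\ref{eq hA}) is $1$ exactly for the words $A_tB_tu$ with $h(u)=-H_t$. The
height in (\ref{eq hB}) is $-H_{t+1}$ exactly for $i=k_t-1$ and $h(u)=1$, and no
prefix of $B_t$ has this height. Hence
\[
Z_{t+1}=(Z_t+2\Psi(B_t))\cup Z_t'\qquad\text{and}\qquad Z_{t+1}'=Z_{t+1}.
\]
So $Z_K$ consists of the sums $2\sum_{t\in I}\Psi(B_t)$ with
$I\subseteq[0,K-1]$. Since $\Psi(A_K)=(1,0)+2\sum_{t<K}\Psi(B_t)$, Point 2
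follows by complementing $I$.

{\em Point 3.} After $A_{K-1}B_{K-1}$, one further $B_{K-1}$ leads to position
$0$. So this prefix has position $\beta_{K-1}=k_{K-1}+2$, and its height is
$1-H_{K-1}$. It is unique because no position repeats.
\end{proof}

A single counter can hold the position, the height and the number of letters
$\la$ at three different scales. The following program $\Walk$ has the
parameters $s,s^2,\alpha s^2,\beta s^2$. It keeps a direction
$\sigma\in\{+1,-1\}$ in its control state, initially $+1$.

\begin{center}
\fbox{\parbox{0.85\textwidth}{
$\Walk$: subtract $2s^2$. Then repeat any number of times one of
\begin{itemize}
\item[($\la$)] test $z\leq-s^2$; add $2\alpha s^2+\sigma s+1$;
\item[($\lb$)] test $z\geq s^2$; set $\sigma:=-\sigma$; add
$-2\beta s^2+\sigma s$.
\end{itemize}}}
\end{center}

\begin{lemma}\label{lem walk}
Let $\alpha,\beta$ be as in Lemma~\ref{lem rotation}, let $z_0\in\Z$ and let
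$s\geq2(|z_0|+\alpha+\beta)$. The counter values with which $\Walk$ can end when
started with $z_0$ are exactly
\[
2s^2\pi(u)+s\,h(u)+|u|_\la+z_0,\qquad u\text{ a prefix of }A_K.
\]
\end{lemma}

\begin{proof}
For every prefix $u$ we have $|h(u)|<s/2$ and $|u|_\la+|z_0|<s/2$. So the last
three summands together have absolute value less than $s^2$. At the displayed
value, the test in ($\la$) therefore succeeds if, and only if, $\pi(u)<0$, and
the test in ($\lb$) succeeds if, and only if, $\pi(u)>0$. The lemma follows by
induction on $|u|$, with $\sigma=(-1)^{|u|_\lb}$.
\end{proof}

\subsection{A fixed automaton for PSPACE}

\begin{lemma}[Table Lemma]\label{lem table}
There is a fixed program $\Up$ with the following property. Given $d\geq1$ and a
finite set $U$ of positive even integers, one can compute in polynomial time
parameter values under which $\Up$ leads from any $z_0\in[-d,0]$ to exactly the
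values in $(z_0+U)\cap[0,d]$.
\end{lemma}

\begin{proof}
The program has the parameters of $\Walk$ and the parameters $d,g,N$. We
abbreviate $C=2d+2$.
\begin{center}
\fbox{\parbox{0.85\textwidth}{
$\Up$:
\begin{itemize}
\item[(1)] Run $\Walk$.
\item[(2)] Subtract $s$; add or subtract $2s^2$ any number of times; test
$-d\leq z\leq g$.
\item[(3)] Subtract $C+1$; subtract $N$ any number of times; test
$0\leq z\leq d$.
\end{itemize}}}
\end{center}
Let $U=\{u_1,\ldots,u_m\}$, and let $N$ be the least power of two above
$(m+2)C+\sum_tu_t$. Put $K=m+1$. For $t=1,\ldots,m$ in turn, choose
$k_{t-1}\in[1,N]$ such that
\begin{equation}\label{eq entry}
2|B_t|_\la\equiv C+u_t\pmod N.
\end{equation}
This is possible. Indeed, $C+u_t$ is even and
$|B_t|_\la=|B_{t-1}|_\la+k_{t-1}|A_t|_\la$, where $|A_t|_\la$ does not depend on
$k_{t-1}$ and is odd, hence invertible modulo $N$. Finally put $k_m=1$, take
$\alpha,\beta$ from Lemma~\ref{lem rotation}, and let $g=\alpha+\beta$ and
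$s=2(d+g)$. These numbers have $O(K\log N)$ bits. They can be computed in
polynomial time, as only the letter counts of the words are needed.

By Lemma~\ref{lem walk}, the possible values just before the test in line (2)
are
\[
(z_0+|u|_\la)+s\bigl(h(u)-1+2s(\pi(u)+j)\bigr),
\]
where $u$ is a prefix of $A_K$ and $j\in\Z$. The first summand lies in $[-d,g]$,
and $s>d+g$. So the test succeeds if, and only if, the second summand is zero.
As $|h(u)-1|<2s$, this means $h(u)=1$ and $j=-\pi(u)$. By Point 2 of
Lemma~\ref{lem rotation} and $|B_0|_\la=0$, the values after line (2) are
exactly
\[
z_0+1+2\sum_{t\in I}|B_t|_\la,\qquad I\subseteq[1,m].
\]

Suppose line (3) leads from such a value to $z'$. Then $z'-z_0\in[0,2d]$, and by
(\ref{eq entry}),
\[
z'-z_0\equiv(|I|-1)C+\sum_{t\in I}u_t\pmod N.
\]
The two sides differ by less than $N$, so they are equal. The right-hand side is
negative for $I=\emptyset$ and exceeds $2d$ for $|I|\geq2$. Hence $z'-z_0\in U$.
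Conversely, $0\leq C+u_t<N$ and (\ref{eq entry}) show that $2|B_t|_\la-C-u_t$ is
a non-negative multiple of $N$. So $I=\{t\}$ leads to $z_0+u_t$ whenever this
number lies in $[0,d]$.
\end{proof}

\begin{corollary}\label{cor poca}
There is a POCA $\Cc_\star$ whose solution set is $\PSPACE$-hard under
polynomial-time many-one reductions.
\end{corollary}

\begin{proof}
The automaton has the parameters of $\Up$ and a parameter $\Lambda$. It
subtracts $d$ and tests $z\leq0$. Then it either tests $z=-\Lambda$ and accepts,
or it runs $\Up$ and repeats. All entries of a $(\{d\},U)$-zigzag lie in
$[-d,d]$, because each is an end of a down-step. Hence, under the valuation from
the Table Lemma, $\Cc_\star$ accepts if, and only if, some $(\{d\},U)$-zigzag
ends in $-\Lambda$. Now apply the Zigzag Lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm fixed}]
Apply Theorem~\ref{thm translation} to $\Cc_\star$ with $r=0$. Its Point 2
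reduces $\Sol(\Cc_\star)$ to the solution set of the resulting PTA, which is in
$\PSPACE$ by Theorem~\ref{thm known}.
\end{proof}

\begin{remark}
Neither number in Theorem~\ref{thm fixed} can be lowered unless
$\PSPACE=\mathsf{P}$. For one clock this follows from Theorem~\ref{thm known}.
For two clocks and one parameter, the construction in \cite[Appendix~A]{GH20}
gives a one-counter automaton, with additional tests modulo constants, that
accepts the same parameter values $N$ and whose accepting runs stay in $[0,4N]$
for large $N$. A two-way finite automaton on a unary word of length $N$ can
follow such a run. It keeps $z\bmod N$ as its head position, and it keeps
$\lfloor z/N\rfloor$ and the residues of $z$ and $N$ modulo the constants in its
state. So the solution set is ultimately periodic.
\end{remark}

\section{The Cube Lemma}\label{sec cube}

So far, the parameter values were supplied by a reduction. For the Capture
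Theorem the automaton must reject wrong values by itself. This section takes the
first step and shows that multiplication is definable.

\subsection{Graphs with three periods}

Call a vector $v=(v_1,v_2,v_3)\in\R^3$ \emph{positive} if all its entries are,
and write $|v|=v_1+v_2+v_3$. Call it \emph{balanced} if it is positive and
$2v_i<|v|$ for all $i$. For a positive integer vector $v$, let $G(v)$ be the
undirected graph on $[0,|v|-1]$ with the edges
\[
\{j,\ j+|v|-v_i\},\qquad i\in\{1,2,3\},\quad j\in[0,v_i-1].
\]
So two vertices are adjacent if, and only if, their distance is one of the three
numbers $|v|-v_i$. Let $\rho(v)$ be the largest among the minima of the
connected components of $G(v)$. Finally, let $T$ be the linear map
$T(v_1,v_2,v_3)=(v_1+v_2+v_3,\,v_1,\,v_2)$.

Point 1 of the next lemma is the reduction step for three periods
from~\cite{AR91,CMR99}.

\begin{lemma}\label{lem graph}
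Let $v$ range over the positive integer vectors.
\begin{enumerate}
\item $\rho(Tv)=\rho(v)<|v|$.
\item If $v$ is balanced, then $\rho(v)\geq|v|/3$.
\item The set of pairs $(v,g)$ with $g\in\N$ and $\rho(v)\leq g$ is definable.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Point 1.} Let $n=|v|$ and $\delta=v_1+v_2=n-v_3$. The graph $G(Tv)$ has
$n+\delta$ vertices, and its edges have the lengths $\delta$, $n+\delta-v_1$ and
$n+\delta-v_2$. Each vertex $j\geq n$ is adjacent to $j-\delta<n$. Contract
these edges, merging $j$ into $j-\delta$. The remaining edges of length $\delta$
are those inside $[0,n-1]$. For $i\in\{1,2\}$ and $j\in[0,v_i-1]$, the edge
$\{j,j+n+\delta-v_i\}$ has its lower end below $n$ and its upper end at least
$n$, so it becomes $\{j,j+n-v_i\}$. The result is $G(v)$. Each removed vertex
was merged into a smaller one, so the minima of the components are unchanged.
The inequality is trivial.

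{\em Point 2.} Let $w=\max_iv_i\geq|v|/3$. Every edge has its lower end below
$w$ and its upper end at least $|v|-w>w$. So the vertex $w$ is isolated.

{\em Point 3.} Call a vertex \emph{good} if it is connected to a vertex in
$[0,g]$. Then $\rho(v)\leq g$ says that all vertices are good. A POCA can verify
that a vertex given by a linear term is good: it loads the term, takes steps
$\pm(|v|-v_i)$ while testing $0\leq z\leq|v|-1$, and finally tests $z\leq g$. It
therefore suffices to show that all vertices are good as soon as the four
vertices $|v|-1$ and $|v|-v_i-1$ are.

Suppose not. Since $|v|-1$ is good, there is a vertex $j$ that is not good such
that $j+1$ is good. Take a shortest path $j+1=j_0,j_1,\ldots,j_l$ with
$j_l\leq g$. Since $j>g$ we have $l\geq1$, and $j_0,\ldots,j_{l-1}$ are larger
than $g$, hence positive. So $j_0-1,\ldots,j_{l-1}-1$ is a path from $j$. If
$j_l\geq1$, it extends to $j_l-1\leq g$. If $j_l=0$, then $j_{l-1}=|v|-v_i$ for
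some $i$, and the path ends in the good vertex $|v|-v_i-1$. In both cases $j$ is
good, a contradiction.
\end{proof}

\subsection{A polynomial upper bound}

The map $T$ has determinant $1$ and characteristic polynomial $X^3-X^2-X-1$. Its
roots are an irrational number $\tau\approx1.839$ and two non-real numbers
$\theta,\bar\theta$, where $\tau|\theta|^2=1$.

\begin{lemma}[Cube Lemma]\label{lem cube}
There are a definable relation $\Cube\subseteq\N\times\N^3$ and a constant $c$
such that
\begin{enumerate}
\item $\Cube(g,v)$ implies $v_1\leq cg^3$, and
\item $\Cube\bigl(g,(g^2,\lfloor g^2/\tau\rfloor,\lfloor
g^2/\tau^2\rfloor)\bigr)$ holds for all sufficiently large $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Left eigenvectors of $T$ give linear maps $\lambda:\R^3\to\R$ and
$\kappa:\R^3\to\CC$ with $\lambda(Tv)=\tau\lambda(v)$ and
$\kappa(Tv)=\theta\kappa(v)$, such that $(\lambda,\kappa):\R^3\to\R\times\CC$ is
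bijective. By the Perron--Frobenius theorem we may take $\lambda$ with positive
coefficients. So on positive vectors $\lambda(v)$ and $|v|$ agree up to constant
factors. The kernel of $\kappa$ is spanned by $(\tau^2,\tau,1)$ and contains no
non-zero integer vector.

For $\lambda(v)>0$ put
\[
\zeta(v)=\kappa(v)/\lambda(v)\qquad\text{and}\qquad
\mathcal{N}(v)=\lambda(v)|\kappa(v)|^2=\lambda(v)^3|\zeta(v)|^2.
\]
Then $\mathcal{N}(Tv)=\mathcal{N}(v)$ and $|\zeta(Tv)|=\omega|\zeta(v)|$, where
$\omega=|\theta|/\tau<1$. We scale $\kappa$ so that $|\zeta|\leq1$ on positive
vectors. The map $\zeta$ is invariant under positive scaling, and it is an
affine bijection from the plane $\lambda=1$ onto $\CC$. Hence there are
$\epsilon>0$ and a non-empty open set $H\subseteq\CC$ such that, whenever
$\lambda(v)>0$,
\[
|\zeta(v)|\leq\epsilon\ \Longrightarrow\ v\text{ is positive},\qquad\qquad
\zeta(v)\in H\ \Longrightarrow\ v\text{ is balanced}.
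\]

For a polynomial $f\in\Z[X]$ with $f(\tau)>0$ let $w_f=f(\theta)/f(\tau)$. The
integer matrix $f(T)$ commutes with $T$ and satisfies
\[
\lambda(f(T)v)=f(\tau)\lambda(v),\qquad\zeta(f(T)v)=w_f\,\zeta(v).
\]
The numbers $w_f$ are dense in $\CC$. Indeed, $f\mapsto(f(\tau),f(\theta))$ maps
the real polynomials of degree at most two onto $\R\times\CC$, the rational ones
are dense among them, and clearing denominators does not change $w_f$. So for
every $\xi\neq0$ there is an $f$ with $w_f\xi\in H$, and this is an open
condition on $\xi$. By compactness there is a \emph{finite} set $\mathcal{F}$ of
such polynomials with the following property:
\begin{equation}\label{eq cover}
\text{for every }\xi\in\CC\text{ with }\omega\leq|\xi|\leq1
\text{ there is }f\in\mathcal{F}\text{ with }w_f\xi\in H.
\end{equation}

Call an integer vector $v$ \emph{$g$-tame} if it is positive and, for every
$f\in\mathcal{F}$, the vector $f(T)v$ is positive and $\rho(f(T)v)\leq g$. This
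relation between $v$ and $g$ is definable by Lemmas~\ref{lem closure}
and~\ref{lem graph}. In what follows, all implied constants are absolute.

\medskip
\noindent{\em Claim 1.} If $v$ is $g$-tame, then $\mathcal{N}(v)=O(g^3)$.

\smallskip
We have $0<|\zeta(v)|\leq1$. So there is $n\geq0$ such that the integer vector
$u=T^{-n}v$ satisfies $\omega\leq|\zeta(u)|\leq1$. By (\ref{eq cover}), $f(T)u$
is balanced for some $f\in\mathcal{F}$. Since $f(T)v=T^nf(T)u$,
Lemma~\ref{lem graph} gives
\[
g\geq\rho(f(T)v)=\rho(f(T)u)\geq|f(T)u|/3=\Omega(\lambda(u)).
\]
The claim follows from $\mathcal{N}(v)=\mathcal{N}(u)\leq\lambda(u)^3$.

\medskip
\noindent{\em Claim 2.} There are constants $\epsilon',c'>0$ such that every
integer vector $v$ with $\lambda(v)>0$ and $|\zeta(v)|\leq\epsilon'$ is $g$-tame
for all $g\geq c'\mathcal{N}(v)^{1/3}$.

\smallskip
Let $\epsilon'=\epsilon/\max(1,\max_{f\in\mathcal{F}}|w_f|)$. As
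$\zeta(v)\neq0$, there is $n\geq0$ such that $u=T^{-n}v$ satisfies
$\omega\epsilon'\leq|\zeta(u)|\leq\epsilon'$. Then $u$ and all $f(T)u$ with
$f\in\mathcal{F}$ are positive, and hence so are $v$ and all $f(T)v$. By
Lemma~\ref{lem graph},
\[
\rho(f(T)v)=\rho(f(T)u)<|f(T)u|=O(\lambda(u)).
\]
The claim follows from
$\mathcal{N}(v)=\mathcal{N}(u)\geq(\omega\epsilon')^2\lambda(u)^3$.

\medskip
Let $\Cube(g,v)$ state that both $v$ and $v+(1,0,0)$ are $g$-tame. For one of
these two vectors, $|\kappa|$ is at least the positive constant
$|\kappa(1,0,0)|/2$, and for both we have $\lambda=\Omega(v_1)$. So Claim 1
gives Point 1. In Point 2, both vectors are at bounded distance from the point
$g^2(1,\tau^{-1},\tau^{-2})$ of the kernel of $\kappa$. Hence they satisfy
$\lambda=\Theta(g^2)$ and $|\kappa|=O(1)$. This gives $|\zeta|=O(g^{-2})$ and
$\mathcal{N}^{1/3}=O(g^{2/3})$, so Claim 2 applies for large $g$.
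\end{proof}

\begin{corollary}\label{cor mult}
Equalities, inequalities and congruences between polynomials with integer
coefficients are definable. The modulus may be a polynomial, too.
\end{corollary}

\begin{proof}
We first define $w=g^2$. Consider the condition
\begin{equation}\label{eq square}
\Cube(g,(w,v_2,v_3))\ \wedge\ \bigwedge_{j=0}^{3}\ (g+j)\mid(w-j^2).
\end{equation}
Since $g^2\equiv j^2\pmod{g+j}$, the divisibilities say that $w-g^2$ is a
multiple of $\mathrm{lcm}(g,g+1,g+2,g+3)$, which is at least $g^4/6$. The first
conjunct gives $|w-g^2|\leq cg^3+g^2$. So for large $g$, condition
(\ref{eq square}) implies $w=g^2$. Conversely, for large $g$ and $w=g^2$ it
holds with the witnesses from Point 2 of the Cube Lemma, which can be computed
in polynomial time. The finitely many small $g$ are handled by an explicit
disjunction.

Multiplication is now definable by $2ab=(a+b)^2-a^2-b^2$. Finally, introduce a
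witness for each monomial and apply Lemma~\ref{lem closure}.
\end{proof}

\section{On digits and polynomial time}\label{sec digits}

In this section we apply the Rotation Lemma a second time, now with all $k_t$
equal. In that case the numbers $\alpha$ and $\beta$ can be certified by a Pell
equation.

\subsection{The Digit Lemma}

\begin{lemma}[Digit Lemma]\label{lem digit}
The following relation $\Dig(M,K,W,X)$ is definable:
\[
M\geq2,\qquad K\geq1,\qquad W=M^K,\qquad
X=\sum_{t\in I}M^t\ \text{ for some }I\subseteq[0,K-1].
\]
\end{lemma}

\begin{proof}
For $k\geq1$ write $b=2k+2$, and define $\gamma_k(0)=0$, $\gamma_k(1)=1$ and
$\gamma_k(t+1)=b\gamma_k(t)-\gamma_k(t-1)$. We recall three classical
facts~\cite[Chapter~2]{Mat93}.
\begin{itemize}
\item[(F1)] $(b-1)^t\leq\gamma_k(t+1)\leq b^t$. This follows by induction.
\item[(F2)] Natural numbers $e>e'$ satisfy $e^2-bee'+e'^2=1$ if, and only if,
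$(e,e')=(\gamma_k(K),\gamma_k(K-1))$ for some $K\geq1$. Indeed, the recurrence
preserves the equation. Conversely, if $e'\geq1$, then
$be'-e=(e'^2-1)/e\in[0,e'-1]$. So $(e',be'-e)$ is a smaller solution, and the
descent ends in $(1,0)$.
\item[(F3)] $M^t\equiv\gamma_k(t+1)+(M-b)\gamma_k(t)\pmod{bM-M^2-1}$. Both sides
agree for $t\in\{0,1\}$ and satisfy the same recurrence modulo $bM-M^2-1$.
\end{itemize}

Apply the Rotation Lemma with $k_0=\cdots=k_{K-1}=k$, and let
$(e,e')=(\gamma_k(K),\gamma_k(K-1))$. The linear map $S$ that sends
$(\alpha_{t+1},\beta_{t+1})$ to $(\alpha_t,\beta_t)$ has trace $b$ and
determinant $1$. By the Cayley--Hamilton theorem $S^K=eS-e'\,\mathrm{Id}$.
Applying this to $(1,2)$ gives
\begin{equation}\label{eq alphabeta}
\alpha=(2k+5)e-e',\qquad\beta=(k+2)e-2e'.
\end{equation}
The definitions of the words give $\Psi(B_{t+2})=b\Psi(B_{t+1})-\Psi(B_t)$ with
$\Psi(B_0)=(0,1)$ and $\Psi(B_1)=(k,b-1)$. Hence
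\begin{equation}\label{eq psi}
\Psi(B_t)=\bigl(k\gamma_k(t),\ \gamma_k(t+1)-\gamma_k(t)\bigr).
\end{equation}

\medskip
\noindent{\em Step 1: prefixes.} Let $\Pre(k,e,e',i,j,\eta)$ state that
$k\geq1$, that $(e,e')=(\gamma_k(K),\gamma_k(K-1))$ for some $K\geq1$, and that
$A_K$ has a prefix $u$ with $\Psi(u)=(i,j)$ and $h(u)=1-\eta$. We show that
$\Pre$ is definable.

The condition on $(k,e,e')$ is definable by (F2) and Corollary~\ref{cor mult}.
Take $\alpha,\beta$ from (\ref{eq alphabeta}) and let
$s=2(\alpha+\beta+i+\eta)$. By Corollary~\ref{cor mult} we can require that
witness parameters hold the values $s,s^2,\alpha s^2,\beta s^2$, and that the
difference of two further ones is
\[
2s^2(-1+i\alpha-j\beta)+s(1-\eta)+i.
\]
We also require that $\Walk$ can lead from $0$ to this value. By
Lemma~\ref{lem walk}, this means that the value equals
$2s^2\pi(u)+s\,h(u)+|u|_\la$ for a prefix $u$. Reducing modulo $s$ gives
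$|u|_\la=i$. Then $h(u)\equiv1-\eta\pmod{2s}$, and both sides have absolute
value below $s$, so they are equal. Finally $\pi(u)=-1+i\alpha-j\beta$, which
gives $|u|_\lb=j$. Conversely, a prefix with these properties yields the
required run.

\medskip
\noindent{\em Step 2: the index.} Let $\Ind(k,K,e,e')$ state that $k,K\geq1$ and
$(e,e')=(\gamma_k(K),\gamma_k(K-1))$. By Point 3 of the Rotation Lemma, the
height at position $k+2$ is $-k(K-1)$, so it determines the index. Hence
$\Ind(k,K,e,e')$ holds if, and only if, $K\geq1$ and there are $i,j$ with
\[
\Pre(k,e,e',i,j,1+k(K-1))\qquad\text{and}\qquad-1+i\alpha-j\beta=k+2,
\]
where $\alpha,\beta$ are given by (\ref{eq alphabeta}). The witness is
$(i,j)=\Psi(A_{K-1}B_{K-1})$. It can be computed in polynomial time, since
$K\leq\|e\|$ by (F1). So $\Ind$ is definable.

\medskip
\noindent{\em Step 3: change of base.} Let $M\geq2$ and $K\geq1$. Require
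$\Ind(M,K+1,k,k')$ for witnesses $k,k'$. Then $k=\gamma_M(K+1)>M^K$ by (F1). For
this $k$ let $b=2k+2$ and $\Delta=bM-M^2-1$, and note that $\Delta>k$. Require
further
\[
\Ind(k,K,e,e')\qquad\text{and}\qquad\Pre(k,e,e',1+2ki,2j,0)
\]
for witnesses $e,e',i,j$. By Point 2 of the Rotation Lemma and (\ref{eq psi}),
the pairs $(i,j)$ that satisfy this are exactly those with
\[
i=\sum_{t\in I}\gamma_k(t),\qquad i+j=\sum_{t\in I}\gamma_k(t+1)
\qquad\text{for some }I\subseteq[0,K-1].
\]
Finally, require $W<k$, $X<k$ and
\[
W\equiv Me-e'\pmod\Delta,\qquad X\equiv(i+j)+(M-b)i\pmod\Delta.
\]
By (F3) the right-hand sides are congruent to $M^K$ and to $\sum_{t\in I}M^t$.
Both of these numbers are below $k<\Delta$. So the last conditions say exactly
that $W=M^K$ and $X=\sum_{t\in I}M^t$. For a tuple in $\Dig$, all witnesses have
$O(K^2\log M)$ bits and can be computed in time polynomial in $\|W\|$, since $I$
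can be read off from $X$.
\end{proof}

\subsection{Verifying computations}

The next lemma follows the arithmetization in~\cite{AM76,JM84}. We include the
proof because we need witnesses that can be computed in polynomial time.

\begin{lemma}\label{lem P}
Every relation $L\subseteq\N^r$ that is decidable in polynomial time is
definable.
\end{lemma}

\begin{proof}
For $\mu\in\N^r$ and $n\geq1$ with $\mu_1,\ldots,\mu_r<2^n$, let $w$ be the word
of length $n$ whose $t$-th letter consists of the $t$-th least significant bits
of $\mu_1,\ldots,\mu_r$. There is a deterministic one-tape machine with the
following behaviour. It starts on ${\vdash}w{\dashv}$ with its head on $\vdash$,
and it never overwrites or moves beyond the end markers. It accepts only if
$\mu\in L$. If $\mu\in L$ and $n$ is at least a fixed polynomial in $\|\mu\|$,
then it accepts in time polynomial in $n$. Such a machine runs a decision
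procedure for $L$ and gives up if it lacks space.

Write configurations as words of length $n+2$ over an alphabet $\Gamma$, with
the state attached to the scanned cell. Let $c_0c_1c_2\cdots$ consist of one
symbol $\dashv$ followed by all successive configurations, where a halting
configuration is repeated forever. The head never crosses an end marker, so
there is a fixed function $\delta:\Gamma^3\to\Gamma$ with
\begin{equation}\label{eq local}
c_{t+n+3}=\delta(c_t,c_{t+1},c_{t+2})\qquad\text{for all }t\geq0.
\end{equation}
Identify $\Gamma$ with $[0,|\Gamma|-1]$ in such a way that the input letter with
bits $b_1,\ldots,b_r$ is $\sum_i2^{i-1}b_i$. The symbols $c_0$, $c_1$ and
$c_{n+2}$ do not depend on $\mu$ or $n$.

We use witnesses $n,K\geq1$ and $M$, together with the powers $2^n$, $M^n$ and
$M^K$, which are available by the Digit Lemma. We require $M>2^n+|\Gamma|^3+2$
and the following conditions, which are definable by Corollary~\ref{cor mult}
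and the Digit Lemma.
\begin{enumerate}
\item For each $i$ we have $\mu_i<2^n$, and there is $Y_i$ with
$\Dig(M,n,M^n,Y_i)$ and $Y_i\equiv\mu_i\pmod{M-2}$. Since $M\equiv2\pmod{M-2}$
and $M-2>2^n$, the base-$M$ digits of $Y_i$ are then the bits of $\mu_i$. So
\[
J:=c_0+c_1M+M^2\sum_{i=1}^r2^{i-1}Y_i+c_{n+2}M^{n+2}
\quad\text{equals}\quad\sum_{t=0}^{n+2}c_tM^t.
\]
\item For each $a=(a_0,a_1,a_2)\in\Gamma^3$ there is $X_a$ with
$\Dig(M,K,M^K,X_a)$, and $(M-1)\sum_aX_a=M^K-1$. No carries occur in this sum.
So for every $t<K$ there is exactly one triple $a^{(t)}$ such that digit $t$ of
$X_{a^{(t)}}$ is $1$.
\item For $Z_j=\sum_aa_jX_a$ with $j\in\{0,1,2\}$, and $Z_3=\sum_a\delta(a)X_a$,
we have
\[
Z_0\equiv c_0+MZ_1,\qquad Z_1\equiv c_1+MZ_2,\qquad
Z_0\equiv J+M^{n+3}Z_3\pmod{M^K}.
\]
\item $X_a>0$ for some $a$ such that $a_0$ carries the accepting state.
\end{enumerate}

Compare digits in Condition 3. The first two congruences give
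$a^{(t)}=(a_0^{(t)},a_0^{(t+1)},a_0^{(t+2)})$ for $t+2<K$. The third gives
$a_0^{(t)}=c_t$ for $t\leq n+2$, and $a_0^{(t+n+3)}=\delta(a^{(t)})$ for
$t\geq0$, as far as the indices are below $K$. By (\ref{eq local}) and
induction, $a_0^{(t)}=c_t$ for all $t<K$. So Condition 4 implies that the
machine accepts, and $\mu\in L$.

Conversely, let $\mu\in L$. Choose $n$ and $K$ polynomial in $\|\mu\|$ such that
the accepting state appears among $c_0,\ldots,c_{K-1}$, and let
$M=2^n+|\Gamma|^3+3$. The triples $a^{(t)}=(c_t,c_{t+1},c_{t+2})$ satisfy all
conditions, and all witnesses can be computed in polynomial time.
\end{proof}

\section{Proof of the Capture Theorem}\label{sec proof}

Clearly Point 3 of Theorem~\ref{thm capture} implies Point 2. If Point 2 holds
for a PTA $\A$, then $\mu\in L$ is equivalent to $(\mu,\wit(\mu))\in\Sol(\A)$.
So Point 1 follows from Theorem~\ref{thm known}.

Now let $L\subseteq\N^r$ be in $\PSPACE$. By Corollary~\ref{cor poca} there is a
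polynomial-time computable function $f$ such that $\mu\in L$ if, and only if,
$f(\mu)\in\Sol(\Cc_\star)$. The graph of $f$ is definable by Lemma~\ref{lem P}.
By Lemma~\ref{lem closure}, so is
\[
\{(\mu,\nu)\mid\nu=f(\mu)\text{ and }\nu\in\Sol(\Cc_\star)\},
\]
and so is its polynomial projection $L$. Thus $L$ is a polynomial projection of
$\Sol(\Cc)$ for some POCA $\Cc$, with some witness function $\wit$.

Let $\A$ be the PTA with $r+2$ parameters that Theorem~\ref{thm translation}
provides for $\Cc$. By Point 1 of that theorem, $(\mu,p,q)\in\Sol(\A)$ implies
$\mu\in L$. If $\mu\in L$, then its Point 2, applied to $(\mu,\wit(\mu))$,
computes in polynomial time $p$ and $q$ with $(\mu,p,q)\in\Sol(\A)$. This proves
Theorem~\ref{thm capture}. Corollary~\ref{cor elimination} is the case where $L$
is the solution set of a PTA.\qed

\begin{remark}\label{rem emptiness}
The construction is effective in a machine for $L$ and its polynomial space
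bound. It applies to the set of numbers $\mu$ such that a given Turing machine
halts within $\|\mu\|$ steps. So no algorithm decides whether the solution set
of a two-clock PTA is empty.
\end{remark}

\section{Conclusion}

Up to polynomial projections, the hierarchy of parametric timed automata by
their number of clocks has two levels. One clock stays within the semilinear
sets. Two clocks give all of $\PSPACE$, and further clocks add nothing. Already
for one particular automaton with two clocks and two parameters, checking a
single valuation is as hard as reachability in arbitrary timed automata. Unless
$\NP=\PSPACE$, the solution set of this automaton has no description in any
formalism whose fixed expressions define sets in $\NP$.

Two questions remain. First, every solution set of a PTA is in nondeterministic
linear space, whereas our witnesses have polynomial length. We do not know
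whether clocks can be eliminated with witnesses of linear length. Second, our
automata receive their program through the parameter values. It would be
interesting to know what two clocks can compute when the constants are fixed
irrational algebraic numbers and only the automaton varies.

\appendix

\section{Proof of the translation (Theorem~\ref{thm translation})}
\label{app translation}

Let $\Cc$ have the parameters $\mu_1,\ldots,\mu_r,\nu_1,\ldots,\nu_k$. We first
replace the $\nu_j$ by two parameters, and then replace the counter by two
clocks.

\subsection{How to pack parameters}

We need a standard bound on counter values. There is an integer $c\geq1$,
depending only on $\Cc$, with the following property. If $\Cc$ accepts a
valuation whose entries are at most $m$, where $m\geq1$, then it does so by a
run with $|z|\leq cm^2$. To see this, split the updates into unit steps, keep
the sign of $z$ in the control state, and let the final states count down to
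zero. This gives an ordinary one-counter automaton with $n=O(m)$ states.
Consider a peak of a shortest accepting run. For each positive level up to the
peak, record the state at the last visit to that level before the peak and the
state at the first visit after it. If the peak exceeded $n^2$, two levels would
have the same record, and cutting out the two segments between them would
shorten the run.

Let $m_j$ be the linear term $1+3jq$, for $j\in[1,k]$. We build a POCA $\Cc'$
with the parameters $\mu_1,\ldots,\mu_r,p,q$. For each $j$, it first adds $p$,
subtracts $m_j$ any number of times, tests $0\leq z\leq q$, and returns the
counter to zero. This phase can be passed if, and only if, all residues
$\nu_j:=p\bmod m_j$ are at most $q$. Then $\Cc'$ behaves like $\Cc$, except that
each update $\pm\nu_j$ is replaced by the following program:
\begin{center}
test $-q\leq z\leq q$;\quad add $\pm p$;\quad add $\mp m_j$ any number of
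times;\quad test $-q\leq z\leq q$.
\end{center}
If this program leads from $z$ to $z'$, then $z'\equiv z\pm\nu_j\pmod{m_j}$, and
the two sides differ by at most $3q<m_j$. So $z'=z\pm\nu_j$. Hence
$(\mu,p,q)\in\Sol(\Cc')$ implies $(\mu,\nu)\in\Sol(\Cc)$ for the tuple $\nu$ of
residues.

Conversely, let $(\mu,\nu)$ be given, and let $m$ be the maximum of $1$ and its
entries. Put $q=k!\,cm^2$. The numbers $m_j$ are pairwise coprime. Indeed, a
common prime divisor of $m_j$ and $m_{j'}$ with $j\neq j'$ does not divide $3q$,
so it would divide $j-j'$ and hence $q$, which is impossible. By the Chinese
Remainder Theorem we can compute in polynomial time some $p\geq q$ with
$p\bmod m_j=\nu_j$ for all $j$. If $(\mu,\nu)\in\Sol(\Cc)$, take an accepting
run with $|z|\leq cm^2\leq q$. Then $\Cc'$ can follow this run with all counter
values in $[-2p,2p]$. Moreover $p\geq1$, and $p$ is the largest parameter value
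of $\Cc'$.

\subsection{How to keep the counter in two clocks}

The PTA $\A$ has clocks $x$ and $y$ and the parameters of $\Cc'$. Its control
state stores a state of $\Cc'$ and a number $i\in[-3,2]$. Between two simulated
steps, $y=0$ and $x$ has a value $\xi\in[0,p]$. This represents the counter
value $z=ip+\xi$. Initially $i=0$, and the final states are those of $\Cc'$ with
arbitrary $i$.

Write $\langle x=e\rangle$ for a rule with guard $x=e$ that resets only $x$, and
similarly $\langle y=e\rangle$. The table shows four sequences of rules, and the
values of $(x,y)$ after each rule when starting from $(\xi,0)$.
\[
\begin{array}{lll}
\text{(a)}&\langle y=e\rangle\langle x=p\rangle\langle y=p\rangle
&(\xi+e,0),\ (0,p-\xi-e),\ (\xi+e,0)\\[2pt]
\text{(b)}&\langle x=p\rangle\langle y=e\rangle\langle x=p\rangle
\langle y=p\rangle
&(0,p-\xi),\ (\xi+e-p,0),\ (0,2p-\xi-e),\ (\xi+e-p,0)\\[2pt]
\text{(c)}&\langle x=p\rangle\langle x=e\rangle\langle y=p\rangle
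&(0,p-\xi),\ (0,p-\xi+e),\ (\xi-e,0)\\[2pt]
\text{(d)}&\langle x=e\rangle\langle y=p\rangle
&(0,e-\xi),\ (\xi-e+p,0)
\end{array}
\]
A rule can be applied if, and only if, the tested clock has not yet exceeded the
value in the guard. It follows that each sequence can be executed if, and only
if, the final value of $x$ shown in the table lies in $[0,p]$.

An update $+e$ is simulated either by (a), or by (b) while increasing $i$. An
update $-e$ is simulated either by (c), or by (d) while decreasing $i$. Between
simulated steps $\A$ may also perform the updates $+0$ and $-0$ in this way
without changing the state of $\Cc'$. This switches between the two
representations of a multiple of $p$. The test $z\geq0$ is simulated by the rule
$\langle y=0\rangle$ in states with $i\geq0$, and the test $z\leq0$ by the same
rule in states with $i\leq-1$.

Under every valuation, each simulated step is a correct step of $\Cc'$. So
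$\Sol(\A)\subseteq\Sol(\Cc')$. Together with the previous subsection, this gives
Point 1 of Theorem~\ref{thm translation} and the ``if'' direction of Point 2.

For the other direction, let $p,q$ be the values computed from
$(\mu,\nu)\in\Sol(\Cc)$, and take an accepting run of $\Cc'$ within $[-2p,2p]$.
Every update has $e\leq p$, so one of its two simulations can be executed, and
$i$ stays in $[-3,2]$. Every $z\geq0$ has a representation with $i\geq0$, and
every $z\leq0$ has one with $i\leq-1$. So $\A$ can follow the run, and
$(\mu,p,q)\in\Sol(\A)$.\qed

\end{document}
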